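# Discs, Trees and the Critical Modulus of the Heisenberg Group

Claude

*Autonomous unpublished manuscript*

## Abstract

A Hölder map from a disc to the Heisenberg group factors through a tree when its exponent exceeds $2/3$, by a theorem of Züst. For any exponent below $2/3$, every Lipschitz loop bounds a Hölder disc, by a theorem of Wenger and Young. We show that the exponent $2/3$ belongs to the rigid side, and that the transition takes place at a positive, finite power of a logarithm beyond it.

More precisely, consider maps with modulus of continuity $t^{2/3}\log^\beta(1/t)$. For $\beta\le 10^{-4}$, every such map from a disc factors through a tree. For $\beta\ge 4$, every Lipschitz loop bounds such a disc. The first result comes from comparing the area of the disc with the vertical perimeter of a set bounded by its image. The second comes from a family of long relators in the integer Heisenberg group, which can be subdivided with almost no waste.

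# 1 Introduction

## 1.1 Overview

A path in the Heisenberg group is a path in the plane together with a running total of the area it sweeps out. A loop is therefore a plane loop of signed area zero, such as a figure eight. To fill it with a disc, we must fill the plane loop so that *every* loop in the disc again has signed area zero. A smooth disc can do this only if it is degenerate, but a sufficiently rough disc has more freedom. How rough must it be?

A count suggests the answer. Besides its area, a plane loop has first moments. These add up when we cut a disc into pieces, and a piece of size $\rho$ contributes at most about $\rho^3$. Cut the unit square into $t^{-2}$ squares of side $t$, and suppose each is sent to a set of size $\rho$. If the boundary loop has a nonzero moment, then $t^{-2}\rho^3$ must stay away from zero. So $\rho$ is at least about $t^{2/3}$.

When $\rho$ is comparable to $t^{2/3}$, the count gives no contradiction, but it leaves the disc very little room. Its image is then a surface of finite perimeter, and such a surface looks like a vertical wall at most scales. The shadow of a wall on the plane has no area, so the pieces of the disc that stay on the wall carry no moments. Thus the disc must leave the wall at every scale, and it spends some of its own area each time. Eventually there is none left.

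With slightly more roughness, these excursions become cheap enough for their costs to have a finite sum. We shall see that the extra roughness needed is a power of a logarithm.

## 1.2 Introduction

Let $\mathbb H$ be the three-dimensional Heisenberg group, with its Carnot–Carathéodory metric $d$. Gromov [3] began the study of Hölder maps into $\mathbb H$, and showed that a surface admits no $\alpha$-Hölder embedding when $\alpha>2/3$.

More is true. A map $f\colon\Omega\to\mathbb H$ **factors through a tree** if it is a composite of continuous maps $\Omega\to T\to\mathbb H$, where $T$ is a metric tree. Wenger and Young [6] proved that Lipschitz discs in $\mathbb H$ factor through trees, and Züst [9] extended this to all exponents $\alpha>2/3$. Wenger and Young [7] then showed that $2/3$ cannot be lowered: for every $\alpha<2/3$, every Lipschitz loop bounds an $\alpha$-Hölder disc.

Neither argument reaches $\alpha=2/3$. Züst's estimate needs the modulus to be $o(t^{2/3})$, while the construction of Wenger and Young loses a constant factor at each of infinitely many steps. To see what happens in between, we use the finer scale of moduli
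$$\omega_\beta(t)=t^{2/3}\log^\beta(2+1/t),\qquad \beta\ge 0 .$$
We call a map $f$ **$\beta$-critical** if, for some constant $C$,
$$d(f(p),f(q))\le C\,\omega_\beta(\operatorname{dist}(p,q)).$$
The $0$-critical maps are the $2/3$-Hölder maps. On a bounded domain, every $\beta$-critical map is $\alpha$-Hölder for all $\alpha<2/3$. We prove two things:

- If $\beta\le 10^{-4}$, every $\beta$-critical map from a disc to $\mathbb H$ factors through a tree.
- If $\beta\ge4$, every Lipschitz loop in $\mathbb H$ bounds a $\beta$-critical disc.

In particular, all Lipschitz loops bound $\alpha$-Hölder discs if and only if $\alpha<2/3$. We have not optimized the numbers $10^{-4}$ and $4$, and we do not determine the exact value of $\beta$ at which the behavior changes.

## 1.3 Plan of the paper

- In Section 2, we recall the geometry of $\mathbb H$ and attach a number, the flux, to each Hölder square.
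- In Section 3, we show that a square with nonzero flux separates space, and we find a ball in which its image resembles a vertical wall.
- In Section 4, we show that this is impossible when $\beta=10^{-4}$.
- In Section 5, which does not depend on Sections 3 and 4, we build $4$-critical discs.
- In Section 6, we assemble the main theorems.

## 1.4 Prior work

Two substantial results are used without proof. One is the vertical versus horizontal inequality of Naor and Young [5], stated as Theorem 3.4. The other is Züst's criterion for a planar map to factor through a tree [9], stated as Theorem 6.1.

Several ideas also come from elsewhere. The use of winding numbers to study Hölder surfaces is due to Le Donne and Züst [4, 9], and the material of Section 2 is essentially known. Franchi, Serapioni and Serra Cassano [2] proved that sets of finite perimeter are infinitesimally vertical. Choosing a good scale by pigeonholing, to make such a statement quantitative, follows Cheeger, Kleiner and Naor [1]. The method of building a disc from nested perforated discs is that of Wenger and Young [7]. What we add to it is a choice of relators, and an arrangement of holes, whose losses are summable.

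# 2 Heisenberg geometry and winding numbers

We write $A\lesssim B$ when $A\le CB$ for a constant $C$, and $A\asymp B$ when $A\lesssim B\lesssim A$. In this section, all constants are absolute.

## 2.1 The Heisenberg group

The **Heisenberg group** $\mathbb H$ is $\mathbb R^3$ with the product
$$(x,y,z)(x',y',z')=(x+x',\,y+y',\,z+z'+xy').$$
We use two projections to the plane:
$$\operatorname{sh}(x,y,z)=(x,y),\qquad \pi(x,y,z)=(y,z).$$
We call the first the **shadow**. We often write a point as $(t,v)$, where $t$ is its first coordinate and $v$ is its image under $\pi$.

A path is **horizontal** if $dz=x\,dy$ along it, and its length is the Euclidean length of its shadow. The resulting length metric $d$ is left-invariant, and
$$d\big((x,y,z),(x',y',z')\big)\asymp |x'-x|+|y'-y|+|z'-z-x(y'-y)|^{1/2}. \tag{2.1}$$
Write $B(q,\rho)$ for a closed ball and $\mathcal N_\rho(A)$ for the closed $\rho$-neighborhood of a set $A$. Volume means Lebesgue measure. We need the following standard facts.

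- The ball $B(q,\rho)$ has volume $\asymp\rho^4$, and $\pi(B(q,\rho))$ has area $\lesssim\rho^3$.
- The shadow is $1$-Lipschitz, and $d((t,v),(t',v))=|t-t'|$.
- The element $Z^t=(0,0,t)$ is central, and $\sqrt{|t|}\lesssim d(q,qZ^t)\le4\sqrt{|t|}$.
- The **dilation** $\delta_s(x,y,z)=(sx,sy,s^2z)$ is an automorphism that multiplies distances by $s$.
- The map $J(x,y,z)=(y,x,xy-z)$ is an isometric automorphism.

## 2.2 Winding numbers

Integrals along Hölder curves of exponent greater than $1/2$ exist as limits of Riemann sums [8]. The exponent $5/8$, which lies between $1/2$ and $2/3$, will be enough for us.

**Proposition 2.1.** *Let $\gamma=(\gamma_1,\gamma_2)\colon[0,1]\to\mathbb R^2$ be a closed curve with $|\gamma(s)-\gamma(t)|\le|s-t|^{5/8}$. Its image has area zero, and its winding number $w$ satisfies $\|w\|_{6/5}\lesssim1$. For every smooth function $g$,*
$$\oint g(\gamma)\,d\gamma_2=\int_{\mathbb R^2}(\partial_1g)\,w .$$

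*Proof.* The image is covered by $2^j$ discs of radius $2^{-5j/8}$, so it has area zero.

Let $w_j$ be the winding number of the polygon with vertices $\gamma(i2^{-j})$. Then $w_0=0$, and $w_j\to w$ off the image of $\gamma$. The difference $w_{j+1}-w_j$ is a signed sum of the indicator functions of $2^j$ triangles, each of area at most $2^{-5j/4}$. Hence
$$\|w_{j+1}-w_j\|_{6/5}\le 2^j\,2^{-25j/24}=2^{-j/24},$$
and $w_j\to w$ in $L^{6/5}$ with the required bound.

Green's formula holds for each polygon. The line integral along the $j$th polygon differs from a Riemann sum for $\gamma$ by $O(2^j2^{-5j/4})$, so the formula passes to the limit. ∎

Now let $(x,y,z)$ be a $5/8$-Hölder path in $\mathbb H$. By (2.1), its increments over a time interval of length $\Delta s$ satisfy $\Delta z=x\,\Delta y+O(|\Delta s|^{5/4})$. The errors disappear in Riemann sums, so
$$\int dz=\int x\,dy,\qquad \int y\,dz=\int xy\,dy. \tag{2.2}$$

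## 2.3 The flux of a square

Let $Q$ be a square, and let $f=(x,y,z)\colon Q\to\mathbb H$ be $5/8$-Hölder. Write $w_Q$ for the winding number of $\operatorname{sh}\circ f|_{\partial Q}$, and $D_Q$ for that of $\pi\circ f|_{\partial Q}$. These are Brouwer degrees, so they vanish off $\operatorname{sh}f(Q)$ and $\pi f(Q)$, respectively. The **flux** of $Q$ is
$$\Phi(Q)=\oint_{\partial Q}y\,dz .$$
Proposition 2.1 and (2.2) let us compute it in either projection:
$$\int w_Q=0,\qquad \Phi(Q)=\int D_Q=\int y\,w_Q(x,y)\,dx\,dy. \tag{2.3}$$
The last expression shows that a square with a thin shadow has little flux.

**Proposition 2.2.** *Suppose $Q$ has diameter $t$, and $d(f(p),f(q))\le\rho\,(|p-q|/t)^{5/8}$ on $Q$. Let $A$ be the area of $\operatorname{sh}f(Q)$. Then*
$$\int|w_Q|\lesssim\rho^2,\qquad\int|D_Q|\lesssim\rho^3,\qquad|\Phi(Q)|\lesssim\rho^3\,(A/\rho^2)^{1/6}.$$

*Proof.* Choose $(x_0,y_0,z_0)\in f(Q)$, and parameterize $\partial Q$ by $[0,1]$ at constant speed. By (2.1), the curves
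$$\Big(\frac{x-x_0}{\rho},\frac{y-y_0}{\rho}\Big)\qquad\text{and}\qquad\Big(\frac{y-y_0}{\rho},\frac{z-z_0-x_0(y-y_0)}{\rho^2}\Big)$$
have $5/8$-Hölder constants $\lesssim1$. They are affine images of our two projected curves, under maps of determinant $\rho^{-2}$ and $\rho^{-3}$. Proposition 2.1 gives the first two estimates.

Hölder's inequality improves the first to $\int|w_Q|\lesssim\rho^2(A/\rho^2)^{1/6}$. By (2.3), we have $\Phi(Q)=\int(y-y_0)w_Q$. Since $|y-y_0|\le\rho$ wherever $w_Q\neq0$, the third estimate follows. ∎

# 3 Walls from flux

Our goal in this section and the next is to show that a critical square has no flux. So fix
$$\beta=10^{-4},$$
let $Q_0=[0,1]^2$, and suppose for a contradiction that $f=(x,y,z)\colon Q_0\to\mathbb H$ is $\beta$-critical with $\Phi(Q_0)\ne0$. Put $\Sigma=f(Q_0)$, and let $\mu$ be the pushforward of area under $f$. This is a probability measure on $\Sigma$.

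In these two sections, constants may depend on $f$ and on the choices made in Section 3.1. They do not depend on the large parameter $K$ introduced in Section 3.2.

## 3.1 The two sides of the image

By (2.3), there is an open disc $U\subset\mathbb R^2$, disjoint from $\pi f(\partial Q_0)$, on which $D_{Q_0}$ is a nonzero constant. Let $S=\mathbb R\times U$, and choose $R$ with $|x|<R$ on $Q_0$. For $(t,v)\in S\setminus\Sigma$, define
$$u(t,v)=\deg(\pi f,O_t,v),\qquad O_t=\{p\in\operatorname{int}Q_0:\ x(p)<t\}.$$
This counts, with signs, how often the line $\mathbb R\times\{v\}$ crosses our square before time $t$. The degree is defined because $\partial O_t\subset\partial Q_0\cup\{x=t\}$, and $\pi f$ omits $v$ on this set.

**Proposition 3.1.** *The function $u$ is locally constant on $S\setminus\Sigma$. It is zero for $t\le-R$ and nonzero for $t\ge R$.*

*Proof.* Take a box $[t_1,t_2]\times V\subset S\setminus\Sigma$, with $V$ a disc. For $v\in V$, the equation $\pi f=v$ has no solution with $t_1\le x\le t_2$. So $u$ is independent of $t$ in the box by excision, and independent of $v$ by homotopy invariance. Finally, $O_t$ is empty for $t\le -R$, and is the whole interior of $Q_0$ for $t\ge R$. ∎

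Let $\varphi$ be the indicator function of the open set $\{u=0\}\subset S\setminus\Sigma$. On each line, we want to mark a point at which both values of $\varphi$ are visible at every scale.

Let $U'$ be the disc concentric with $U$ and of half its radius. For $v\in U'$, the function
$$t\longmapsto\int_0^t\big(\varphi(s,v)-\tfrac12\big)\,ds$$
attains its maximum in $[-R,R]$. Let $\tau(v)$ be the least maximizer. It is a Borel function of $v$, since maxima over intervals can be computed using rational $t$. We call $e(v)=(\tau(v),v)$ the **crossing point** of the line. Let $\lambda$ be the pushforward under $e$ of area on $U'$, and let $a>0$ be its total mass.

**Proposition 3.2.** *For $v\in U'$ and $\rho>0$, the function $\varphi(\cdot,v)$ equals $1$ on at least half of $[\tau(v)-\rho,\tau(v)]$, and equals $0$ on at least half of $[\tau(v),\tau(v)+\rho]$. Moreover:*

1. *Every crossing point lies in $\Sigma$.*
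2. *Each of the sets $\{\varphi=0\}$ and $\{\varphi=1\}$ meets $B(q,2\rho)$ in volume at least $\frac12\rho\,\lambda(B(q,\rho))$.*
3. *For every finite measure $\nu$ on $\mathbb H$, we have $\int\nu(B(q,\rho))\,d\lambda(q)\lesssim\rho^3\,\nu(\mathbb H)$.*

*Proof.* The first statement follows from the maximality of $\tau(v)$. It shows that $\varphi$ is not constant near $e(v)$, which gives (1). Integrating it over all $v$ with $e(v)\in B(q,\rho)$ gives (2).

By Fubini's theorem, the integral in (3) equals $\int\lambda(B(q,\rho))\,d\nu(q)$. And $\lambda(B(q,\rho))$ is at most the area of $\pi(B(q,\rho))$, which is $\lesssim\rho^3$. ∎

## 3.2 A finite range of scales

Over a finite range of scales, we can treat the logarithm as a large constant. Let $K$ be large. From now on, all statements are for sufficiently large $K$. Since $f$ is $\beta$-critical, there is a number $\Lambda\asymp K^\beta$ such that
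$$d(f(p),f(q))\le\Lambda t^{2/3}\Big(\frac{|p-q|}{t}\Big)^{5/8}\qquad\text{whenever }|p-q|\le t\text{ and }e^{-2K}\le t\le1. \tag{3.1}$$
Taking $t=(\rho/\Lambda)^{3/2}$, we see that every ball centered on $\Sigma$ uses up a definite amount of the domain:
$$\mu(B(q,\rho))\gtrsim\rho^3/\Lambda^3\qquad\text{for }q\in\Sigma\text{ and }e^{-K}\le\rho\le1. \tag{3.2}$$
It follows that, for any $A\subset\Sigma$ and the same range of $\rho$,
$$\operatorname{vol}\mathcal N_\rho(A)\lesssim\Lambda^3\rho\;\mu(\mathcal N_\rho(A)). \tag{3.3}$$
To see this, take a maximal subset of $A$ whose points are more than $2\rho$ apart. Its size is bounded using (3.2), and the balls of radius $4\rho$ around its points cover $\mathcal N_\rho(A)$.

At many crossing points, $\lambda$ obeys a lower bound like (3.2).

**Proposition 3.3.** *There is a Borel set $G$ of crossing points with $\lambda(G)\ge a/2$, such that*
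$$\lambda(B(q,\rho))\gtrsim\rho^3/\Lambda^3\qquad\text{for }q\in G\text{ and }5e^{-K}\le\rho\le1 .$$

*Proof.* Consider the balls $B(q,\rho)$, with $q\in\Sigma$ and $e^{-K}\le\rho\le1$, for which
$$\lambda(B(q,5\rho))<\tfrac a2\,\mu(B(q,\rho)).$$
The Vitali covering lemma gives a countable disjoint subfamily whose fivefold enlargements cover them all. Since $\mu$ is a probability measure, these enlargements have total $\lambda$-measure at most $a/2$. Let $G$ consist of the crossing points outside them. At a point of $G$ the displayed inequality fails for every $\rho$ in the range, and (3.2) finishes the proof. ∎

## 3.3 Choosing a ball

The reason $\Sigma$ looks vertical is the following inequality. Here $\nabla h=(\partial_xh,\ \partial_yh+x\,\partial_zh)$ is the horizontal gradient.

**Theorem 3.4** (Naor and Young [5, Theorem 1.1]). *Every smooth, compactly supported $h\colon\mathbb H\to\mathbb R$ satisfies*
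$$\int_0^\infty\Big(\frac1{\sqrt t}\int_{\mathbb H}|h(q)-h(qZ^t)|\,dq\Big)^4\,\frac{dt}t\ \lesssim\ \Big(\int_{\mathbb H}|\nabla h|\Big)^4 .$$

By mollification and Fatou's lemma, the same holds for compactly supported functions that are Lipschitz with respect to $d$. We now fix
$$\varepsilon=\Lambda^{-313}.$$

**Proposition 3.5.** *There are a scale $\ell\in[e^{-K/4},e^{-K/8}]$ and a point $q_0\in G$ such that the ball $B=B(q_0,10\ell)$ lies in $S$, and:*

1. $\mu(B)\lesssim\ell^3$;
2. $\mu\big(B(q_0,\ell)\setminus\mathcal N_{\varepsilon\ell}(G)\big)\lesssim\varepsilon^{16}\ell^3$;
3. $\displaystyle\frac1{\ell^2}\int_{\ell^2}^{2\ell^2}\int_{B(q_0,\ell)}|\varphi(q)-\varphi(qZ^t)|\,dq\,dt\lesssim\varepsilon^3\ell^4$.

*Proof.* Fix a smooth function $\chi$, independent of $K$, which is compactly supported in $S$ and equals $1$ near $[-R,R]\times\overline{U'}$. Define
$$h=\chi\,\varphi\,\min\{1,\ e^Kd(\cdot,\Sigma)\}.$$
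A geodesic in $S$ joining two points with different values of $\varphi$ must meet $\Sigma$. So $h$ is Lipschitz, with $|\nabla h|\lesssim e^K$ on $\mathcal N_{e^{-K}}(\Sigma)$ and $|\nabla h|\lesssim1$ elsewhere. By (3.3),
$$\int|\nabla h|\lesssim\Lambda^3,\qquad\int|h-\chi\varphi|\lesssim\Lambda^3e^{-K}. \tag{3.4}$$

First we choose the scale. Let $I$ be the number of powers $\ell=\varepsilon^i$ lying in $[e^{-K/4},e^{-K/8}]$. Then $I\asymp K/\log K$, so $I\ge K^{4/5}$. Since $\varepsilon^{-4}\asymp K^{0.1252}$, this gives
$$I^{-1/4}\le\varepsilon^4 .$$
As $\ell$ runs through these powers, the intervals $[\ell^2,2\ell^2]$ are disjoint. So are the sets
$$E_\ell=\mathcal N_\ell(G)\setminus\mathcal N_{\varepsilon\ell}(G).$$
By Theorem 3.4, Markov's inequality and Hölder's inequality, some $\ell$ satisfies both
$$\mu(E_\ell)\lesssim I^{-1}\le\varepsilon^{16}$$
and
$$\frac1{\ell^2}\int_{\ell^2}^{2\ell^2}\int_{\mathbb H}|h(q)-h(qZ^t)|\,dq\,dt\lesssim\Lambda^3I^{-1/4}\ell\le\varepsilon^3\ell .$$
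By (3.4), the bound $\lesssim\varepsilon^3\ell$ also holds with $\chi\varphi$ in place of $h$.

Now we choose the point. Consider three measures: $\mu$, its restriction to $E_\ell$, and the measure with density
$$\frac1{\ell^2}\int_{\ell^2}^{2\ell^2}|(\chi\varphi)(q)-(\chi\varphi)(qZ^t)|\,dt .$$
Their total masses are $\lesssim1$, $\lesssim\varepsilon^{16}$ and $\lesssim\varepsilon^3\ell$. Recall that $\lambda(G)\ge a/2$. By Proposition 3.2(3) and Markov's inequality, there is $q_0\in G$ at which each of the three measures $\nu$ satisfies
$$\nu(B(q_0,10\ell))\lesssim\ell^3\nu(\mathbb H).$$
This gives (1). It gives (2) because $B(q_0,\ell)\subset\mathcal N_\ell(G)$. Since $\ell$ is small, $\chi=1$ on $B$. As $B$ contains $B(q_0,\ell)Z^t$ for $0\le t\le2\ell^2$, we also get (3). ∎

# 4 The flux vanishes

Keep the ball supplied by Proposition 3.5. We will first show that the part of $\Sigma$ near its center has a thin shadow. Then we will find a bundle of parallel segments that needs more flux than such a shadow can carry. All the radii used below lie between $\varepsilon\ell$ and $10\ell$, so (3.2), (3.3) and Proposition 3.3 apply to them.

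## 4.1 A thin shadow

**Proposition 4.1.** *The shadow of $\Sigma\cap B(q_0,\ell/2)$ has area $\lesssim\Lambda^3\varepsilon\ell^2$.*

*Proof.* Let $q\in\Sigma\cap B(q_0,\ell/2)$. We claim that $d(q,G)\le2\varepsilon\ell$. Otherwise, the ball $B(q,\varepsilon\ell)$ lies in $B(q_0,\ell)\setminus\mathcal N_{\varepsilon\ell}(G)$. By (3.2), it has $\mu$-measure $\gtrsim\varepsilon^3\ell^3/\Lambda^3\ge\varepsilon^4\ell^3$, which contradicts Proposition 3.5(2).

So some point of $G$ lies within $3\varepsilon\ell$ of $q$. Propositions 3.2(2) and 3.3 now give
$$\operatorname{vol}\big(B(q,5\varepsilon\ell)\cap\{\varphi=j\}\big)\gtrsim\varepsilon^4\ell^4/\Lambda^3\qquad\text{for }j=0,1. \tag{4.1}$$

Choose a maximal set of points $q_1,\dots,q_m\in\Sigma\cap B(q_0,\ell/2)$ whose shadows are more than $20\varepsilon\ell$ apart. Put $B_i=B(q_i,5\varepsilon\ell)$, and slide this ball upward by $t\in[\ell^2,2\ell^2]$. There are two possibilities.

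- The ball $B_iZ^t$ misses $\Sigma$. Then $\varphi$ is constant on it, and (4.1) gives
$$\int_{B_i}|\varphi(q)-\varphi(qZ^t)|\,dq\gtrsim\varepsilon^4\ell^4/\Lambda^3 .$$
- The ball $B_iZ^t$ meets $\Sigma$. Then (3.2) gives
$$\mu\big(B(q_iZ^t,10\varepsilon\ell)\big)\gtrsim\varepsilon^3\ell^3/\Lambda^3 .$$

In either case,
$$1\lesssim\frac{\Lambda^3}{\varepsilon^4\ell^4}\int_{B_i}|\varphi(q)-\varphi(qZ^t)|\,dq+\frac{\Lambda^3}{\varepsilon^3\ell^3}\,\mu\big(B(q_iZ^t,10\varepsilon\ell)\big).$$
Sum this over $i$ and average over $t$. The balls $B_i$ are disjoint and lie in $B(q_0,\ell)$, so the first term contributes $\lesssim\Lambda^3/\varepsilon$ by Proposition 3.5(3).

The balls in the second term lie in $B$. A given point can belong to $B(q_iZ^t,10\varepsilon\ell)$ for only one $i$, as we see by taking shadows, and only for a set of $t$ of length $\lesssim\varepsilon^2\ell^2$. So the second term contributes
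$$\lesssim\frac{\Lambda^3}{\varepsilon^3\ell^3}\,\varepsilon^2\mu(B)\lesssim\Lambda^3/\varepsilon .$$
Thus $m\lesssim\Lambda^3/\varepsilon$. By maximality, the shadow is covered by $m$ discs of radius $20\varepsilon\ell$. ∎

## 4.2 A segment through the wall

We need three more small numbers:
$$\eta=\Lambda^{-7},\qquad\kappa=\Lambda^{-15},\qquad\theta=\Lambda^{-50}.$$

**Proposition 4.2.** *There is a segment $[t_1,t_2]\times\{v_0\}\subset B(q_0,\ell/5)$ whose endpoints are at distance greater than $\eta\ell$ from $\Sigma$, and such that $u(t_1,v_0)\ne u(t_2,v_0)$.*

*Proof.* Let $V$ be the set of $v$ with $e(v)\in B(q_0,\ell/10)$. By Proposition 3.3, it has area $\gtrsim\ell^3/\Lambda^3$. On the other hand, apply (3.3) to $A=\Sigma\cap B(q_0,\ell/2)$ and use Proposition 3.5(1). We get
$$\operatorname{vol}\big(\mathcal N_{\eta\ell}(\Sigma)\cap B(q_0,\ell/5)\big)\lesssim\Lambda^3\eta\ell^4 .$$
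By Fubini's theorem, there is $v_0\in V$ for which the segment
$$[\tau(v_0)-\ell/10,\ \tau(v_0)+\ell/10]\times\{v_0\}$$
meets $\mathcal N_{\eta\ell}(\Sigma)$ in length $\lesssim\Lambda^6\eta\ell=\ell/\Lambda$. This length is less than $\ell/20$. By Proposition 3.2, we can therefore choose, outside $\mathcal N_{\eta\ell}(\Sigma)$, a point of the left half where $\varphi=1$ and a point of the right half where $\varphi=0$. ∎

## 4.3 Counting the crossings

**Proposition 4.3.** *If $\beta\le10^{-4}$, every $\beta$-critical map from a square to $\mathbb H$ has zero flux.*

*Proof.* After rescaling the square and increasing $\beta$, a counterexample puts us in the situation of Section 3. Take the segment from Proposition 4.2. Give the target of $\pi$ the norm
$$\|(y,z)\|=\max\{|y|/\ell,\ |z-t_1y|/\ell^2\},$$
and define a bump function by
$$\psi(v)=\max\{0,\ 1-\|v-v_0\|/\kappa\}.$$
Then $\int\psi\asymp\kappa^2\ell^3$. Two estimates follow from (2.1). First,
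$$\|\pi(q)-\pi(q')\|\lesssim d(q,q')/\ell\qquad\text{for }q,q'\in B(q_0,\ell). \tag{4.2}$$
Second, for $(t,v)$ in the box $P=[t_1,t_2]\times\operatorname{supp}\psi$,
$$d((t,v),(t,v_0))\lesssim\sqrt\kappa\,\ell. \tag{4.3}$$
Note that $\sqrt\kappa/\eta\to0$ as $K\to\infty$. So $P\subset B(q_0,\ell/4)$, and each end of $P$ lies in a ball that misses $\Sigma$. It follows that
$$n=u(t_2,v)-u(t_1,v)$$
is the same nonzero integer for all $v\in\operatorname{supp}\psi$.

Cut $Q_0$ into equal squares of diameter $t$, chosen so that $\rho=\Lambda t^{2/3}$ lies between $\theta\ell$ and $2\theta\ell$. By (3.1), Proposition 2.2 applies to each of them with this value of $\rho$. Let $\mathcal Q$ be the set of squares whose images meet $P$. These images lie in $B(q_0,\ell/2)$. Each square has area $\asymp\rho^3/\Lambda^3$, so Proposition 3.5(1) gives
$$|\mathcal Q|\,\rho^3\lesssim\Lambda^3\ell^3. \tag{4.4}$$

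No point of $\Sigma\cap P$ has first coordinate within $\rho$ of $t_1$ or $t_2$. Indeed, by (4.3), such a point would be within $\eta\ell$ of an endpoint of our segment. Hence $t_1<x<t_2$ on every square in $\mathcal Q$. So for $v\in\operatorname{supp}\psi$, the solutions of $\pi f=v$ with $t_1\le x\le t_2$ are exactly the solutions lying in squares of $\mathcal Q$. Additivity of the degree gives
$$\sum_{Q\in\mathcal Q}D_Q(v)=n\qquad\text{for almost every }v\in\operatorname{supp}\psi .$$

Multiply by $\psi$ and integrate. The function $D_Q$ is supported in $\pi f(Q)$, where $\psi$ varies by $\lesssim\theta/\kappa$, thanks to (4.2). Using (2.3) and Propositions 2.2 and 4.1,
$$\Big|\int\psi D_Q\Big|\lesssim|\Phi(Q)|+\frac\theta\kappa\int|D_Q|\lesssim\rho^3\left[\Big(\frac{\Lambda^3\varepsilon}{\theta^2}\Big)^{1/6}+\frac\theta\kappa\right]=2\rho^3\Lambda^{-35}.$$
Summing with the help of (4.4), we find
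$$\Lambda^{-30}\ell^3=\kappa^2\ell^3\lesssim|n|\int\psi\lesssim\Lambda^{-32}\ell^3 .$$
Since $\Lambda\to\infty$ as $K\to\infty$, this is a contradiction. ∎

# 5 Discs from long relators

We turn to the construction of discs. Following Wenger and Young [7], we cut a loop into smaller loops, put these on the boundaries of holes in a square, and repeat inside each hole.

The difficulty is waste. A loop magnified by a factor $M$ can be cut into about $CM^3$ unit loops, and the constant $C$ compounds from one step to the next. We avoid this by using long, thin loops, for which the corresponding constant is close to $1$. In this section, constants are absolute unless they concern a particular loop to be filled.

## 5.1 Long relators

The **integer Heisenberg group** $\Gamma=\mathbb Z^3\subset\mathbb H$ is generated by $X=(1,0,0)$ and $Y=(0,1,0)$. Write $[g,h]=ghg^{-1}h^{-1}$, and let $c$ be the *word* $[X,Y]$. It represents the central element $Z$, and
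$$\Gamma=\langle X,Y\mid[X,c],[Y,c]\rangle .$$
Let $\mathcal R_N$ be the set of words
$$[X^j,c]^{\pm1},\qquad[Y^j,c]^{\pm1},\qquad 1\le j\le N,$$
together with the empty word. An **$N$-lasso** is a word $grg^{-1}$ with $r\in\mathcal R_N$. For a positive integer $M$, let $\delta_Mw$ be the result of substituting $X^M$ for $X$ and $Y^M$ for $Y$ in the word $w$.

**Proposition 5.1.** *Let $1\le N\le M$ and $r\in\mathcal R_N$. In the free group on $X$ and $Y$, the word $\delta_Mr$ is a product of at most $(N+4)M^2$ $M$-lassos, each of length $\lesssim M^2$.*

*Proof.* Call it a *move* to replace a subword $X^jc$ by $cX^j$, or $Y^jc$ by $cY^j$, where $0\le j\le M$. If a move changes $w$ to $w'$, then $w=lw'$ in the free group, where $l$ is an $M$-lasso whose conjugator is a prefix of $w$.

We can sort $X^MY^M$ into the opposite order by $M^2$ applications of the free identity $XY=cYX$. After each application, we bring the new $c$ to the front:
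$$c^mX^iY^j\,c\cdots\ \longrightarrow\ c^mX^i\,c\,Y^j\cdots\ \longrightarrow\ c^{m+1}X^iY^j\cdots .$$
This takes two moves. At the end we have $c^{M^2}Y^MX^M$, and every intermediate word has length $\lesssim M^2$. Hence
$$\delta_Mc=P\,c^{M^2},$$
where $P$ is a product of $2M^2$ lassos of length $\lesssim M^2$. For $j\le N$, it follows that
$$\delta_M[X^j,c]=(X^{jM}PX^{-jM})\,[X^{jM},c^{M^2}]\,P^{-1}.$$
It takes $jM^2$ moves to turn $X^{jM}c^{M^2}$ into $c^{M^2}X^{jM}$. So the middle factor is a product of $jM^2$ lassos, for a total of $(j+4)M^2$. All have length $\lesssim M^2$, because $j\le M$.

The same calculation works for $[Y^j,c]$, and taking inverses covers the remaining cases. ∎

## 5.2 Perforated squares

Let $\mathcal G$ be the Cayley graph of $\Gamma$, drawn in $\mathbb H$ with horizontal edges of length $1$. Let $\mathcal G_s=\delta_s\mathcal G$, with its path metric. The inclusion of $\mathcal G_s$ in $\mathbb H$ is $1$-Lipschitz. We have $\mathcal G_s\subset\mathcal G_{s/M}$, and a path that spells $w$ in the first graph spells $\delta_Mw$ in the second.

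We will use two kinds of homotopy in such a graph.

- **Free reduction.** Suppose two $D$-Lipschitz paths on $[0,1]$ are homotopic relative to their endpoints. Then they are joined by an $O(D)$-Lipschitz homotopy within the union of their images. To get it, lift both paths to the universal covering tree and move along geodesics at constant speed.
- **Reeling in.** A lasso of length at most $D$ is joined to its relator loop by an $O(D)$-Lipschitz homotopy within its own image. To get it, shorten the tail at a constant rate, keeping a constant-speed parameterization.

We say that the boundary of a square **spells** a word if it traces that word at constant speed, clockwise from the lower right corner.

**Proposition 5.2.** *Let $2\le N\le M$. Suppose the boundary of a square $Q$ of side $r$ is mapped to $\mathcal G_s$ so as to spell a word in $\mathcal R_N$. Put*
$$n=\lceil M\sqrt{N+4}\,\rceil,\qquad s'=s/M,\qquad r'=(1-1/M)^2\,r/n .$$
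*There are $n^2$ squares of side $r'$ in $Q$, at distance at least $r'/M$ from one another and from $\partial Q$, such that the map extends over the complement of their interiors with the following properties:*

1. *The boundary of each small square spells a word of $\mathcal R_M$ in $\mathcal G_{s'}$.*
2. *The lengths of paths are multiplied by a factor $\lesssim M^{9/2}s'/r'$.*
3. *The image has diameter $\lesssim M^2s'$.*

*Proof.* By Proposition 5.1, the boundary word in $\mathcal G_{s'}$ is freely equal to a product of at most $n^2$ lassos. Adding empty lassos, write it as
$$\prod_{i=1}^n\big(l_{i,1}\,l_{i,2}\cdots l_{i,n}\big).$$
Let $Q'$ be the square concentric with $Q$ of side $(1-1/M)r$, and divide it into an $n\times n$ grid. Send all vertices and vertical edges of the grid to the base point of our loop. Send the horizontal edge in column $i$ at height $j$, read from left to right, to the word $l_{i,1}\cdots l_{i,j}$ at constant speed. For $j=0$, this word is empty.

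The boundary of $Q'$ now traces the whole product, with speed $\lesssim nM^2s'/r'$. We fill the collar between $\partial Q$ and $\partial Q'$ by free reduction. This collar has width $\asymp1/M$ relative to the side of $Q$, so the filling stretches lengths by a factor $\lesssim nM^3s'/r'$.

The boundary of the grid square $(i,j)$ traces a word freely equal to $l_{i,j}$. Inside it, take the concentric square of side $r'$. Fill the collar between the two by freely reducing to $l_{i,j}$ and then reeling in. Again the relative width is $\asymp1/M$, and the stretching is $\lesssim nM^3s'/r'$.

The collars give the required separation, and (1) holds by construction. Since $n\lesssim M^{3/2}$, we get (2). The image lies in the union of the original loop and the lassos. These all pass through the base point and have length $\lesssim M^2s'$, which gives (3). ∎

## 5.3 Iterating the construction

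Each application of Proposition 5.2 wastes a fraction $O(1/N)$ of the available area. So we let $N$ grow just fast enough to make the waste summable.

**Proposition 5.3.** *Every Lipschitz map from the boundary of a square to $\mathcal G$ extends to a $4$-critical map from the square to $\mathbb H$.*

*Proof.* Define
$$N_k=\lceil(k+3)^{24/23}\rceil,\qquad k\ge0 .$$
Then $4\le N_k\le N_{k+1}\le2N_k$ and $\sum1/N_k<\infty$.

Suppose first that the boundary of the unit square spells a word in $\mathcal R_{N_0}$. Start with $r_0=s_0=1$. At step $k\ge1$, apply Proposition 5.2 to every square of generation $k-1$, with $N=N_{k-1}$ and $M=N_k$. This produces the squares of generation $k$. Call their side $r_k$, and put $s_k=s_{k-1}/N_k$.

At this step, $n^2=N_{k-1}N_k^2\,(1+O(1/N_{k-1}))$. Therefore
$$\frac{r_k^2}{N_ks_k^3}=\frac{r_{k-1}^2}{N_{k-1}s_{k-1}^3}\,\big(1+O(1/N_{k-1})\big).$$
The factors on the right are positive, and their product converges to a positive number. So
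$$r_k^2\asymp N_ks_k^3. \tag{5.1}$$
Squares of generation $k$ are separated by gaps of width at least
$$g_k=r_k/N_k\asymp N_k^{-1/2}s_k^{3/2}.$$
The map defined at step $k$ stretches lengths by a factor $\lesssim L_k$, where
$$L_k=N_k^4\,s_k^{-1/2}.$$
Since $L_k$ is increasing, this bound holds everywhere outside the squares of generation $k$.

The numbers $N_k^2s_k$ decrease by a factor of at least $2$ at each step. So, by Proposition 5.2(3), all the values eventually assigned inside a square of generation $k$ lie in a set of diameter $\lesssim N_{k+1}^2s_{k+1}$. This tends to zero. We can thus define the map by a limit at the remaining points, which lie in squares of every generation. Call the resulting map $f$.

Now take points $p$ and $q$ at distance $t$, with $g_{k+1}\le t<g_k$ and $k\ge1$. The segment joining them meets at most one square of generation $k$. Hence
$$\begin{aligned}
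d(f(p),f(q))&\lesssim L_kt+N_{k+1}^2s_{k+1}\\
&\le\big(L_k\,g_k^{1/3}+N_{k+1}^2s_{k+1}\,g_{k+1}^{-2/3}\big)\,t^{2/3}\\
&\lesssim\big(N_k^{23/6}+N_{k+1}^{7/3}\big)\,t^{2/3}\\
&\lesssim k^4\,t^{2/3}.
\end{aligned}$$
Since $t<g_k\le2^{-k}$, this is $\lesssim\omega_4(t)$. For $t\ge g_1$, the same estimate holds because $f$ is bounded.

Finally, any Lipschitz loop in $\mathcal G$ is Lipschitz homotopic to an edge loop. By the presentation of $\Gamma$, the word of this loop is freely equal to a finite product of $1$-lassos. The grid construction of Proposition 5.2 extends the loop to a Lipschitz map on a square with finitely many square holes, each of whose boundaries spells a word in $\mathcal R_1$. We fill these holes as above. ∎

# 6 The critical modulus

We now have both halves of the story. A square that is only slightly rougher than $2/3$-Hölder carries no flux, while a few more powers of the logarithm let us fill every loop in the Cayley graph. It remains to turn the first statement into one about trees, and to extend the second to all loops.

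A metric space is **quasiconvex** if any two points are joined by a path of length at most a fixed multiple of their distance. It is **Lipschitz simply connected** if every Lipschitz loop bounds a Lipschitz disc. Closed Euclidean balls of any dimension have both properties.

**Theorem 6.1** (Züst [9]). *Let $\Omega$ be a compact, quasiconvex, Lipschitz simply connected metric space, and let $F\colon\Omega\to\mathbb R^2$ be $\alpha$-Hölder for some $\alpha>1/2$. Suppose that, for every Lipschitz loop $\gamma$ in $\Omega$, the winding number of $F\circ\gamma$ vanishes almost everywhere. Then $F$ factors through a tree.*

**Theorem 6.2.** *Let $\Omega$ be a compact, quasiconvex, Lipschitz simply connected metric space. If $\beta\le10^{-4}$, every $\beta$-critical map $f\colon\Omega\to\mathbb H$ factors through a tree. In particular, every $2/3$-Hölder map does.*

*Proof.* First let $\Omega=Q_0$. For each square $Q\subset Q_0$, apply Proposition 4.3 to both $f|_Q$ and $J\circ f|_Q$. The map $J$ exchanges the two coordinates of the shadow, so (2.3) gives
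$$\int w_Q=\int y\,w_Q=\int x\,w_Q=0 .$$
Cut $Q_0$ into squares of side $t$. Their images have diameter $\lesssim t^{5/8}$. For any smooth function $g$ on the plane, Taylor's theorem and Proposition 2.2 give
$$\Big|\int g\,w_{Q_0}\Big|\le\sum_Q\Big|\int g\,w_Q\Big|\lesssim t^{-2}\,(t^{5/8})^4=t^{1/2},$$
with a constant depending on $f$ and $g$. Letting $t\to0$, we see that $w_{Q_0}=0$ almost everywhere.

For general $\Omega$, every Lipschitz loop extends to a Lipschitz map $Q_0\to\Omega$, and the composite of this map with $f$ is $\beta$-critical. So $F=\operatorname{sh}\circ f$ satisfies the hypothesis of Theorem 6.1. Write $F=\bar F\circ\sigma$, where $\sigma\colon\Omega\to T$ is a map to a tree. Replacing $T$ by the image of $\sigma$, we may assume $\sigma$ is onto.

Suppose $\sigma(p)=\sigma(q)$, and join $p$ to $q$ by a Lipschitz path $\gamma$. The image of $\sigma\circ\gamma$ is a subtree, so the closed curve $F\circ\gamma$ is contractible within its own image. Its winding number therefore vanishes off that image. By (2.2) and Proposition 2.1,
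$$z(q)-z(p)=\int_\gamma x\,dy=0 .$$
Thus $f$ is constant on the fibers of $\sigma$. Since $\Omega$ is compact, $\sigma$ is a quotient map, and $f$ descends to a continuous map $T\to\mathbb H$. ∎

**Theorem 6.3.** *Every Lipschitz loop in $\mathbb H$ extends to a $4$-critical map from the closed disc to $\mathbb H$.*

*Proof.* Let $\gamma\colon\mathbb R/\mathbb Z\to\mathbb H$ be the loop. View the disc as the annulus $(\mathbb R/\mathbb Z)\times[0,1]$, with a square attached along the circle at height $1$. Tile the part of the annulus of positive height by the rectangles
$$[i2^{-j},(i+1)2^{-j}]\times[2^{-j-1},2^{-j}],\qquad j\ge0 .$$
Send each vertex $(i2^{-j},2^{-j})$ to a point of $\delta_{2^{-j}}\Gamma$ at distance $\lesssim2^{-j}$ from $\gamma(i2^{-j})$. Send each horizontal edge at height $2^{-j}$ to a shortest path in $\mathcal G_{2^{-j}}$. Send each vertical edge going down from that height to a shortest path in $\mathcal G_{2^{-j-1}}$. Parameterize all of these at constant speed.

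Since $\Gamma$ is discrete, each of these paths has a bounded number of edges. So, up to left translation and rescaling, only finitely many loops occur as boundaries of our rectangles. Fill each of these once, using Proposition 5.3, and use translated and rescaled copies of the fillings. Fill the attached square by the same proposition. Call the resulting map $f$, and set $f=\gamma$ at height $0$.

On a rectangle of level $j$, the modulus of continuity of $f$ is
$$\lesssim2^{-j}\omega_4(2^jt)\le\omega_4(t).$$
Also, $d(f(s,h),\gamma(s))\lesssim h$ throughout the annulus.

Now take two points at a small distance $t$. If one has height at most $4t$, the last estimate shows that their images are at distance $\lesssim t$. Otherwise, the segment between them meets a bounded number of pieces of the tiling, and their images are at distance $\lesssim\omega_4(t)$. So $f$ is $4$-critical. ∎

The shadow of the loop $[X,c]$ winds once around the square $[1,2]\times[0,1]$. So no extension of this loop to the disc can factor through a tree. Together with the two theorems, this proves:

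**Corollary 6.4.** *Every Lipschitz loop in $\mathbb H$ bounds an $\alpha$-Hölder disc if and only if $\alpha<2/3$. The infimum $\beta_*$ of those $\beta$ for which every Lipschitz loop bounds a $\beta$-critical disc satisfies*
$$10^{-4}\le\beta_*\le4 .$$

## 6.1 Outlook

The obvious next question is the value of $\beta_*$. Here is a guess, which we have not proved in either direction.

By (5.1), carrying the flux on loops $N$ times longer than they are wide costs a factor of at least about $N^{2/3}$ in the modulus. A surface containing such loops should deviate from a vertical wall by a relative amount of about $1/N$. Theorem 3.4 suggests that the fourth powers of these deviations must be summable over the dyadic scales. At the $k$th scale, the borderline is then $N\approx k^{1/4}$, which points to $\beta_*=1/6$. To reach this value, one would need a construction in which the collars of Proposition 5.2 also carry their share of the flux.
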